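\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\fn}{\mathfrak n}

\begin{document}

\title[Area integrals in higher rank]{Maximal functions and area integrals on symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies Hardy spaces on nilpotent groups with multi-parameter dilations which need not be of product type. The Iwasawa group of every symmetric space of noncompact type is covered. We show that the maximal function and the area function have equivalent $L^p$ quasi-norms for all $0<p<\infty$. As an application, we extend the theorems of Fefferman--Stein and Gundy--Stein to Poisson integrals on symmetric spaces of arbitrary rank, for $p>p_0$ with some $p_0<1$.
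\end{abstract}

\maketitle

\section{Introduction}

Using the approach to Hardy spaces of Rychkov \cite{Ry} and of Izuki, Nogayama, Noi and Sawano \cite{INNS}, we compare maximal functions with area integrals on the boundary of a symmetric space of arbitrary rank. The main interest lies in the range $p\le1$.

We first describe the groups. Write $\mathbb N_0\equiv\{0,1,\ldots\}$. A simply connected nilpotent Lie group $N$ is called \emph{$r$-stratified} if its Lie algebra has a grading
\[
\fn=\bigoplus_{\alpha\in\mathbb N_0^r\setminus\{0\}}\fn_\alpha,
\qquad[\fn_\alpha,\fn_\beta]\subset\fn_{\alpha+\beta},
\]
and is generated by the non-zero spaces $\fn_{e_1},\ldots,\fn_{e_r}$. For $t\in T\equiv(0,\infty)^r$, let $\delta_t$ be the automorphism of $N$ which acts on $\fn_\alpha$ as $t^\alpha$. The main example is the group $N$ in an Iwasawa decomposition $\mathbf G=N\mathbf A\mathbf K$ of a semisimple Lie group of real rank $r$. There the $\fn_\alpha$ are the root spaces, the $e_i$ are the simple roots, and $T\cong\mathbf A$ acts by conjugation.

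A scalar $s>0$ is identified with $(s,\ldots,s)\in T$. With these dilations $N$ is a stratified group. Denote by $|\cdot|$ its Carnot--Carath\'eodory norm, by $B$ the unit ball and by $Q$ the homogeneous dimension, and put $\la y\ra\equiv1+|y|$. The group $S\equiv N\rtimes T$ has the product $(x,t)(y,s)=(x\delta_ty,ts)$, and $z=(x,t)\in S$ acts on $N$ by $z\cdot y\equiv x\delta_ty$. For $f\in\cS'(N)$ and $\varphi\in\cS(N)$ we write
\[
f^z(y)\equiv f(z\cdot y),\qquad
f_\varphi(z)\equiv\la f^z,\varphi\ra=\int_Nf(x\delta_ty)\varphi(y)\,dy.
\]

Fix a basis $\cB$ of $\fn$ made of bases of the spaces $\fn_\alpha$, and regard its elements as left-invariant vector fields. A \emph{monomial} $D$ is a product, possibly empty, of elements of $\cB$. It has a degree $\deg D\in\mathbb N_0^r$, and we put $\ind(D)\equiv\{i:(\deg D)_i>0\}$. Let $\|\eta\|_m$ be the supremum of $\la y\ra^m|D\eta(y)|$ over $y\in N$ and monomials with at most $m$ factors. The grand maximal function is
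\[
\cM_mf(x)\equiv\sup\{|f_\eta(x,t)|:t\in T,\ \eta\in\cS(N),\ \|\eta\|_m\le1\}.
\]
The radial and the admissible maximal functions of a function $u$ on $S$ are
\[
u^+(x)\equiv\sup_{t\in T}|u(x,t)|,\qquad
u^*(x)\equiv\sup_{t\in T,\,y\in B}|u(x\delta_ty,t)|.
\]
The symbols $\lesssim$ and $\sim$ hide constants which do not depend on the functions being estimated.

\begin{theorem}\label{thm:max}
Let $N$ be $r$-stratified and $0<p<\infty$. Also let $\varphi\in\cS(N)$ satisfy $\int\varphi=1$. If $m$ is large enough, then
\[
\|u^+\|_{L^p}\sim\|u^*\|_{L^p}\sim\|\cM_mf\|_{L^p}
\]
for all $f\in\cS'(N)$, where $u=f_\varphi$.
\end{theorem}

\begin{definition}
The Hardy space $H^p(N)$ is the set of all $f\in\cS'(N)$ for which $\|f\|_{H^p}\equiv\|\cM_mf\|_{L^p}$ is finite, with $m$ as in Theorem \ref{thm:max}.
\end{definition}

Our main purpose is to describe $H^p(N)$ by an area integral. Let $\cW$ be the set of monomials $D$ with at most $r$ factors and $\ind(D)=\{1,\ldots,r\}$. With $dt/t\equiv\prod dt_i/t_i$, define
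\[
|\nabla_*u|(x,t)\equiv\Big(\sum_{D\in\cW}|t^{\deg D}D_xu(x,t)|^2\Big)^{\frac12},\qquad
V(u)(x)\equiv\Big(\int_T|\nabla_*u|(x,t)^2\frac{dt}t\Big)^{\frac12},
\]
\[
A(u)(x)\equiv\Big(\int_T\int_B|\nabla_*u|(x\delta_ty,t)^2\,dy\frac{dt}t\Big)^{\frac12}.
\]
For a product of half-planes, $|\nabla_*u|$ is a multiple of $|t_1\cdots t_r\partial_{x_1}\cdots\partial_{x_r}u|$. We say that $f$ \emph{vanishes at infinity} if, for all $\eta\in\cS(N)$ and all $i$, we have $f_\eta(x,t)\to0$ as $t_i\to\infty$ with the other variables fixed.

\begin{theorem}\label{thm:area}
Let $N$, $p$ and $\varphi$ be as in Theorem \ref{thm:max}. Let $f\in\cS'(N)$ and $u=f_\varphi$. Then $f\in H^p(N)$ if and only if $f$ vanishes at infinity and $A(u)\in L^p(N)$. In this case
\[
\|f\|_{H^p}\sim\|A(u)\|_{L^p}\sim\|V(u)\|_{L^p}.
\]
\end{theorem}

Now let $\mathbf G/\mathbf K$ be a Riemannian symmetric space of noncompact type. We identify it with $N\mathbf A=S$, and we identify $N$ with its open dense orbit in the Furstenberg boundary. The $\mathbf K$-invariant probability measure on the boundary has a density $P$ on $N$, and $f_P$ is the Poisson integral of $f$.

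\begin{theorem}\label{thm:sym}
For every Riemannian symmetric space of noncompact type there exists $p_0<1$ with the following property. Let $p_0<p<\infty$, and let $u$ be the Poisson integral of $f\in L^{p_1}(N)$, where $1\le p_1<\infty$. Then
\[
\|u^*\|_{L^p}\sim\|u^+\|_{L^p}\sim\|A(u)\|_{L^p}\sim\|V(u)\|_{L^p}\sim\|f\|_{H^p}.
\]
In particular, $u^*\in L^1(N)$ if and only if $A(u)\in L^1(N)$.
\end{theorem}

The proof shows that $\|f\|_{H^p}$ is dominated by each of the other four quantities for all $p>0$. We do not know whether $\|u^*\|_{L^p}\sim\|A(u)\|_{L^p}$ persists for $p\le p_0$.

Let us compare these theorems with earlier work. In the half-space the equivalence of $u^*$ and $A(u)$ is due to Burkholder, Gundy and Silverstein \cite{BGS} and to Fefferman and Stein \cite{FS72}. The program of carrying this part of analysis over to symmetric spaces goes back to Stein and Kor\'anyi; see \cite{St70,Ko}. For rank one we refer to Kor\'anyi and Putz \cite{KP1} and to Folland and Stein \cite{FoSt}. The polydisc was treated by M.-P. and P. Malliavin \cite{MM}, Gundy and Stein \cite{GS} and Merryfield \cite{Me}, and products of rank one spaces by Kor\'anyi and Putz \cite{KP2}. The closest results are those of Cowling, Fan, Li and Yan \cite{CFLY} on products of stratified groups and of Chen, Cowling, Lee, Li and Ottazzi \cite{CCLLO} on the flag structure of the Heisenberg group. See also \cite{Chen,Rey} for recent work in product settings. In all these cases the averaging operators belonging to different parameters commute.

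They do not commute on an irreducible space of rank at least two. The results available in such settings concern $p>1$. Maximal theorems for Poisson integrals were proved by Stein \cite{St83} and Sj\"ogren \cite{Sj}, following Knapp and Williamson \cite{KW}. Singular integrals were treated by Ricci and Stein \cite{RS} and Stein and Street \cite{SS}, and square functions on triangle buildings by Steger and Trojan \cite{ST}. To our knowledge, neither inequality between $u^*$ and an area function was known for $p\le1$, even on $SL(3,\mathbb R)/SO(3)$.

The Plancherel--P\'olya--Nikol'ski\u\i\ inequality is of no use here. The same obstacle arises in \cite[\S\S2.8, 4, 7]{INNS}, and we take over the remedy used there, which builds on \cite{Ry,StTo}. It combines a reproducing formula involving only finer scales, a pointwise estimate for small powers, and the vector-valued maximal inequality. Being pointwise, such estimates allow us to change kernels inside a product of two functions. Hence Merryfield's energy identity can be used with a different heat kernel, on a different normal subgroup, for each parameter. The second ingredient is an induction on words in the generators of $\fn$, which takes the place of commutativity.

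The paper is arranged as follows. Section \ref{s2} contains preliminaries, and Theorem \ref{thm:max} is proved in Section \ref{s3}. Section \ref{s4} gives estimates in one parameter, from which Theorem \ref{thm:area} is derived in Section \ref{s5}. Section \ref{s6} deals with symmetric spaces and Section \ref{s7} with examples.

\section{Preliminaries}\label{s2}

We fix notation for the size of a distribution in Section \ref{s21}. Maximal inequalities are recalled in Section \ref{s22}, and the reproducing formula is proved in Section \ref{s23}.

\subsection{Seminorms and invariant operators}\label{s21}

For $F\in\cS'(N)$ let $\|F\|_{-m}\in[0,\infty]$ be the supremum of $|\la F,\eta\ra|$ over $\|\eta\|_m\le1$. We set
\[
[D,f]_m(z)\equiv\|D(f^z)\|_{-m},\qquad
a_m\equiv[1,f]_m,\qquad b_m\equiv\sum_{D\in\cW}[D,f]_m.
\]
These quantities do not increase with $m$. For such quantities, $X_m\preceq Y_m$ means that for every $m$ there is $m'$, independent of the functions and points involved, with $X_{m'}\lesssim Y_m$. This relation is transitive. We write $\asymp$ if it holds in both directions. For example, $[WD,f]_m\preceq[D,f]_m$ for $W\in\cB$. We agree that $0\cdot\infty=0$.

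We regard $N$ and $T$ as subgroups of $S$. For $\gamma=(y,s)$ put
\[
\la\gamma\ra\equiv\la y\ra\prod_{i=1}^r\max(s_i,s_i^{-1}).
\]
Define $\eta_\gamma$ by $\la F,\eta_\gamma\ra=\la F^\gamma,\eta\ra$, so that $(\eta_\gamma)_z=\eta_{z\gamma}$. Since $\|\eta_\gamma\|_m\lesssim\la\gamma\ra^{C}\|\eta\|_m$ with $C=C(m)$, we have
\begin{equation}\label{eq:temp}
[D,f]_m(z\gamma)\lesssim\la\gamma\ra^{C}[D,f]_m(z)\qquad(z,\gamma\in S),
\end{equation}
where now $C=C(m,D)$. In particular, $[D,f]_m(z\gamma)\sim[D,f]_m(z)$ for $\gamma$ in a compact set.

Let $\tilde D$ be the right-invariant operator which agrees with $D$ at the identity $e$. Then $\tilde DF(y)=(\Ad(y^{-1})D)F(y)$. The span of $\cW$ is invariant under $\Ad(N)$. Hence each of the families $\{D\}_{D\in\cW}$ and $\{\tilde D\}_{D\in\cW}$ is a combination of the other with polynomial coefficients. It follows that
\begin{equation}\label{eq:lr}
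b_m(z)\asymp\sum_{D\in\cW}\|\tilde D(f^z)\|_{-m}.
\end{equation}
For a smooth function $u$ on $S$ put $u^z(\gamma)\equiv u(z\gamma)$, and let $\tilde D$ act in the variable of $N$. For the same reason,
\begin{equation}\label{eq:lr2}
|\nabla_*u|(z)\le\sum_{D\in\cW}|\tilde Du^z(e)|,\qquad
\sum_{D\in\cW}|\tilde Du^z(\gamma)|\lesssim\la\gamma\ra^C|\nabla_*u|(z\gamma).
\end{equation}

If $\int\eta=0$, then
\begin{equation}\label{eq:div}
\eta=\sum_{W\in\cB}W\eta_W,
\end{equation}
where the maps $\eta\mapsto\eta_W$ are linear and continuous, both on $\cS$ and on $C_c^\infty$. This follows from the Euclidean statement, since each coordinate derivative has the form $\sum_WW\circ p_W$ with polynomials $p_W$; see \cite[Chapter 1]{FoSt}.

\subsection{Maximal inequalities}\label{s22}

List $\cB$ as $W_1,\ldots,W_n$ in order of increasing total degree. The map
\begin{equation}\label{eq:coord}
(\xi_1,\ldots,\xi_n)\mapsto\exp(\xi_1W_1)\cdots\exp(\xi_nW_n)
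\end{equation}
and its inverse are polynomial, and it takes Lebesgue measure to Haar measure. Let $M_k$ be the Hardy--Littlewood operator along the curves $\xi\mapsto x\exp(\xi W_k)$. Let $Mg$ be the maximum of $|g|$ and all $M_{k_1}\cdots M_{k_l}g$ with $k_1<\cdots<k_l$. Since $\delta_t$ is diagonal in the coordinates \eqref{eq:coord},
\begin{equation}\label{eq:av}
\int_\Omega|g(x\delta_ty)|\,dy\lesssim Mg(x)\qquad(x\in N,\ t\in T)
\end{equation}
for each compact $\Omega\subset N$. The same holds for compact subsets of a connected subgroup whose Lie algebra is spanned by a part of $\cB$, with the Haar measure of that subgroup. By the Fefferman--Stein inequality \cite{FS71}, $M$ is bounded on $L^\sigma(N;L^\tau)$ for $1<\sigma<\infty$ and $1<\tau\le\infty$.

For $G\ge0$ on $S$ put $\|G\|_{p,q}\equiv\big\|\|G(x,\cdot)\|_{L^q(dt/t)}\big\|_{L^p(dx)}$, with a supremum if $q=\infty$. Let $L>Q$ and $0<\rho<\min(p,q)$. By \eqref{eq:av}, the integral in the next formula is $\l\!\!\!\phantom{x}\lesssim M[G(\cdot,ts)^\rho](x)$ for $z=(x,t)$. Therefore, uniformly in $s\in T$,
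\begin{equation}\label{eq:vv}
\Big\|z\mapsto\int_N\la y\ra^{-L}G(z(y,s))^\rho\,dy\Big\|_{p/\rho,q/\rho}\lesssim\|G\|_{p,q}^\rho.
\end{equation}

\subsection{An inequality in $\cS'(N)$}\label{s23}

Let $\Gamma\equiv\{(y,2^{-k}):y\in N,\ k\in\mathbb N_0\}$, with the measure $\sum_kdy$. This is a semigroup on which $\la\cdot\ra$ is submultiplicative.

\begin{lemma}\label{lem:rep}
Let $\varphi\in\cS(N)$ with $\int\varphi=1$, and let $L\in\mathbb N$. For large $m$,
\[
\|F\|_{-m}\lesssim\int_\Gamma\la\gamma\ra^{-L}|F_\varphi(\gamma)|\,d\gamma\qquad(F\in\cS'(N)).
\]
\end{lemma}

\begin{proof}
Let $K=rL$. Choose $c_0,\ldots,c_K$ with $\sum c_j=1$ and $\sum c_j2^{-jl}=0$ for $1\le l\le K$, and put $\theta\equiv\sum c_j\varphi_{2^{-j}}$. The curve
\[
s\mapsto\eta*\varphi_s=\int\eta(y)\varphi_{(y,s)}\,dy=\int\eta(\,\cdot\,\delta_sy^{-1})\varphi(y)\,dy
\]
is smooth from $[0,1]$ to $\cS$. Thus Taylor's formula gives, for every $m$ and a suitable $m'$,
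\[
\|\eta-\eta*\theta_s\|_m\lesssim s^{K+1}\|\eta\|_{m'}\qquad(0<s\le1).
\]
Let $\|\cdot\|_m'$ be defined as $\|\cdot\|_m$, but with right-invariant derivatives. These seminorms define the same topology, and
\[
\|\eta*\theta_s\|_m'\le(\|\theta\|_{L^1}+C_ms)\|\eta\|_m'.
\]
Fix a power $\varepsilon$ of $2$ with $\varepsilon(1+\|\theta\|_{L^1})\le1$. Define $\eta^0\equiv\eta$ and $\eta^{k+1}\equiv\eta^k-\eta^k*\theta_{\varepsilon^{k+1}}$. The second estimate gives $\|\eta^k\|_m'\lesssim\varepsilon^{-k}\|\eta\|_m'$. The first then gives $\|\eta^k\|_m\lesssim\varepsilon^{Kk}\|\eta\|_{m''}$ for every $m$ and a suitable $m''$. Hence
\[
\eta=\sum_{k\ge0}\sum_{j=0}^Kc_j\int\eta^k(y)\varphi_{(y,2^{-j}\varepsilon^{k+1})}\,dy
\]
in $\cS$. It remains to apply $F$ and to use the bound for $\|\eta^k\|_L$.
\end{proof}

\section{Proof of Theorem \ref{thm:max}}\label{s3}

We treat maximal functions and square functions together. In this section and in Section \ref{s6},
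\begin{equation}\label{eq:pairs}
(G,c_m,q)=(|u|,a_m,\infty)\quad\text{or}\quad(G,c_m,q)=(|\nabla_*u|,b_m,2).
\end{equation}
Put $\overline G(z)\equiv\|y\mapsto G(zy)\|_{L^q(B)}$. In the first case $\|G\|_{p,q}$, $\|\overline G\|_{p,q}$ and $\|c_m\|_{p,q}$ are the $L^p$ quasi-norms of $u^+$, $u^*$ and $\cM_mf$. In the second case the first two are those of $V(u)$ and $A(u)$. So the next proposition contains Theorem \ref{thm:max}.

\begin{proposition}\label{prop:grand}
Let $0<p<\infty$ and $u=f_\varphi$, where $\varphi\in\cS(N)$ and $\int\varphi=1$. Then $\|G\|_{p,q}\sim\|\overline G\|_{p,q}\sim\|c_m\|_{p,q}$ for all large $m$.
\end{proposition}

\begin{proof}
We have $\tilde Du^z=(\tilde Df^z)_\varphi$. By \eqref{eq:temp}--\eqref{eq:lr2}, $G+\overline G\lesssim c_m$ for every $m$. We claim that, for $0<\rho\le1$, $L>0$ and large $m$,
\begin{equation}\label{eq:power}
c_m(z)^\rho\lesssim I(z)\equiv\int_\Gamma\la\gamma\ra^{-L}G(z\gamma)^\rho\,d\gamma.
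\end{equation}
For $\rho=1$ this is Lemma \ref{lem:rep}, applied to $f^z$ or to $\tilde Df^z$, together with \eqref{eq:lr} and \eqref{eq:lr2}.

For $\rho<1$ put $L'\equiv(L+Q)/\rho$ and $G^{**}(z)\equiv\sup_{\gamma\in\Gamma}\la\gamma\ra^{-L'}G(z\gamma)$. The case $\rho=1$ shows that $c_m\lesssim G^{**}$ for large $m$, and that
\[
\la\gamma\ra^{-L'}G(z\gamma)\lesssim\int_\Gamma\la\gamma\gamma'\ra^{-L'}G(z\gamma\gamma')\,d\gamma'\le G^{**}(z)^{1-\rho}I(z).
\]
Here we used the substitution $\gamma''=\gamma\gamma'$, for which $d\gamma'\le\min(\la\gamma\ra,\la\gamma''\ra)^Qd\gamma''$. Thus $G^{**}(z)^\rho\lesssim I(z)$ whenever $G^{**}(z)<\infty$.

Since $f$ is tempered, $G^{**}$ is finite everywhere if $L$ exceeds a number depending on $f$. As $I$ decreases with $L$, we get $G^\rho\le C_fI$ for every $L$. Applying this at $z\gamma$ and making the same substitution, we find $(G^{**})^\rho\le C_fI$. So $G^{**}(z)$ is finite whenever $I(z)$ is, and \eqref{eq:power} follows.

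Take $\rho<\min(p,1)$ and $L>Q$. Then \eqref{eq:power} and \eqref{eq:vv} give $\|c_m\|_{p,q}\lesssim\|G\|_{p,q}$. The map $\gamma\mapsto\gamma y$ with $y\in B$ preserves the measure of $\Gamma$ and changes $\la\gamma\ra$ by a factor of at most $2$. Averaging over $y$ and using H\"older's inequality, we may replace $G$ by $\overline G$ in \eqref{eq:power}. Hence also $\|c_m\|_{p,q}\lesssim\|\overline G\|_{p,q}$.
\end{proof}

\section{Estimates in one parameter}\label{s4}

In Sections \ref{s41} and \ref{s42}, $U$ is a stratified group. This is the case $r=1$ of our setting. We write $\zeta=(v,s)\in U\rtimes(0,\infty)$ and
\[
F_m^*\equiv[1,F]_m,\qquad F_m^\sharp\equiv\sum_{W\in\cB}[W,F]_m\qquad(F\in\cS'(U)).
\]
The letter $X$ denotes a basis vector of degree one. Section \ref{s43} explains how to transfer estimates from $U$ to $N$.

Let $\theta\in\cS(U)$ with $\int\theta=1$. Apply \eqref{eq:div} to $\eta-(\int\eta)\theta_\gamma$. We see that for every $m$ there is $C$ such that, for all large $m'$,
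\begin{equation}\label{eq:osc}
F_{m'}^*(\zeta)\lesssim|F_\theta(\zeta\gamma)|+\la\gamma\ra^CF_m^\sharp(\zeta).
\end{equation}

\subsection{A kernel-free form of Merryfield's inequality}\label{s41}

\begin{lemma}\label{lem:mer}
Let $F,H\in\cS'(U)$, one of which has compact support. Then
\[
\int_1^\infty\!\!\int_U(F_m^\sharp H_m^*)^2\,dv\frac{ds}s\preceq R_m\equiv
\int_U(F_m^*H_m^*)(v,1)^2\,dv+\int_1^\infty\!\!\int_U(F_m^*H_m^\sharp)^2\,dv\frac{ds}s.
\]
\end{lemma}

\begin{proof}
Fix $m$. The exponents $C$ below depend on $m$ but not on $m'$. The heat kernel $h$ of $\Delta\equiv\sum X^2$ is a symmetric Schwartz function with integral one \cite[Chapter 1]{FoSt}, and $F_h(\cdot,s)=e^{s^2\Delta}F$. Put $\nabla\equiv(sX)_X$. One of $F_h(\cdot,s)$ and $H_h(\cdot,s)$ is a Schwartz function, so we may integrate by parts:
\begin{align*}
s\frac d{ds}\int|F_hH_h|^2\,dv
&\le\int\big(-4|\nabla F_h|^2|H_h|^2-4|F_h|^2|\nabla H_h|^2+16|\nabla F_h||H_h||F_h||\nabla H_h|\big)dv\\
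&\le\int\big(-2|\nabla F_h|^2|H_h|^2+28|F_h|^2|\nabla H_h|^2\big)dv.
\end{align*}
Let $E\equiv|\nabla F_h||H_h|$. Integration over $s\ge1$ bounds $\int_1^\infty\!\int E^2\,dv\,ds/s$ by a multiple of $R_m$. For $s<1$, \eqref{eq:temp} gives $E(v,s)\lesssim s^{-C}(F_m^*H_m^*)(v,1)$. Hence
\begin{equation}\label{eq:energy}
\int_\tau^\infty\!\!\int_UE^2\,dv\frac{ds}s\lesssim\tau^{-C}R_m\qquad(0<\tau\le1).
\end{equation}

Next apply the identity
\[
1=\sum_{j<K}\frac{(-\Delta)^j}{j!}e^\Delta+\frac1{(K-1)!}\int_0^1\tau^{K-1}(-\Delta)^Ke^{\tau\Delta}\,d\tau
\]
to $F^\zeta$ in $\la WF^\zeta,\eta\ra$. Each $W\Delta^j$ is a polynomial in the fields $X$ without constant term. We move all derivatives but one to $\eta$. Given $L$, and taking $K$ and $m'$ large, we obtain a measure $\kappa$ on $U\times(0,1]$ such that
\[
\int\la\gamma\ra^Ld\kappa(\gamma)<\infty,\qquad
F_{m'}^\sharp(\zeta)\le\int|\nabla F_h|(\zeta\gamma)\,d\kappa(\gamma).
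\]
Multiply by $H_{m'}^*(\zeta)$. Under the integral use \eqref{eq:osc} for $H$ with $\theta=h$, and $|\nabla F_h|(\zeta\gamma)\lesssim\la\gamma\ra^CF_m^*(\zeta)$. For large $L$ this gives
\[
(F_{m'}^\sharp H_{m'}^*)(\zeta)\lesssim\int E(\zeta\gamma)\,d\kappa(\gamma)+(F_m^*H_m^\sharp)(\zeta).
\]
If $\gamma=(y,\tau)$, then $\zeta\mapsto\zeta\gamma$ preserves $dv\,ds/s$ and maps $\{s\ge1\}$ onto $\{s\ge\tau\}$. Minkowski's inequality and \eqref{eq:energy} finish the proof.
\end{proof}

\subsection{Estimates in the opposite direction}\label{s42}

We use a classical argument with sawtooth regions; compare \cite{FS72}. Recall that an estimate
\begin{equation}\label{eq:dist}
|\{|g|>\lambda\}|\lesssim|\{\Sigma>\lambda\}|+\lambda^{-2}\int_{\{\Sigma\le\lambda\}}\Sigma^2\qquad(\lambda>0)
\end{equation}
implies $\|g\|_{L^p}\lesssim\|\Sigma\|_{L^p}$ for $0<p<2$. Put
\[
\sigma_m(v)\equiv\Big(\int_1^\infty F_m^\sharp(v,s)^2\frac{ds}s\Big)^{\frac12}.
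\]

\begin{lemma}\label{lem:rev}
Let $F\in\cS'(U)$.
\begin{enumerate}
\item If $0<\rho\le1$ and $\zeta=(v_0,R)$ with $R\ge1$, then
\[
F_m^*(\zeta)^\rho\preceq\int_{|y|\le3}\big(F_m^*(\zeta\cdot y,1)+\sigma_m(\zeta\cdot y)\big)^\rho\,dy.
\]
\item Suppose that $F$ vanishes at infinity. For a measurable set $E$, let $E'$ be the set of all $v\in E$ such that $E$ fills at least half of every ball containing $v$. Let $w$ be an $A_2$ weight on $U$. Then
\[
\int_{E'}F_m^*(v,1)^2\,dv\preceq\int_E\sigma_m^2\,dv,\qquad
\int_UF_m^*(v,1)^2w\,dv\preceq\int_U\sigma_m^2w\,dv.
\]
The last constant depends on $w$ only through its $A_2$ constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(U)$ be even with $\int\phi=1$, and write $\dot\phi\equiv\partial_s\phi_s|_{s=1}$. By \eqref{eq:div} and stratification, $\dot\phi=\sum X\psi_X=\sum\tilde X\psi_X'$ with $\psi_X,\psi_X'\in C_c^\infty$. Pairing with the coordinates of the first layer, which are odd, shows that $\int\psi_X=\int\psi_X'=0$. Since $(X\psi)*\phi=\psi*\tilde X\phi$, the function $\theta\equiv\phi*\phi$ satisfies $\dot\theta=\sum_\nu\psi^\nu*\eta^\nu$. This sum is finite, and all $\psi^\nu,\eta^\nu$ have integral zero. After a dilation they are supported in the unit ball. Therefore
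\[
g_R\equiv F_\theta(\cdot,R)-F_\theta(\cdot,1)=\Pi(\chi_{\{1\le s\le R\}}Y),\qquad Y\equiv(F_{\eta^\nu})_\nu,
\]
where
\[
\Pi Y(v)\equiv\sum_\nu\int_0^\infty\!\!\int_U\psi^\nu(y)Y_\nu(v\delta_sy,s)\,dy\frac{ds}s.
\]
We have $|Y|\lesssim F_m^\sharp$. The operator $\Pi$ is the adjoint of a Littlewood--Paley operator, and is a Hilbert space valued Calder\'on--Zygmund operator. So it is bounded from $L^2(w\,dv\,ds/s)$ to $L^2(w)$ for $w\in A_2$. In particular,
\begin{equation}\label{eq:w}
\int|g_R|^2w\,dv\lesssim\int\sigma_m^2w\,dv.
\end{equation}

Let $\mathcal E$ be the set of $(v,s)$ with $1\le s\le R$ such that $E$ fills at least half of the ball with center $v$ and radius $s$. Let $E_R'$ be the set of $v$ such that all balls containing $v$ with radius in $[1,R]$ are of this kind. On $E_R'$ we have $g_R=\Pi(\chi_{\mathcal E}Y)$. By \eqref{eq:temp}, at a point of $\mathcal E$ the quantity $|Y|^2$ is dominated by the average of $\chi_EF_m^\sharp(\cdot,s)^2$ over the corresponding ball. Hence
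\begin{equation}\label{eq:saw}
\int_{E_R'}|g_R|^2\,dv\lesssim\int_{\mathcal E}|Y|^2\,dv\frac{ds}s\lesssim\int_E\sigma_m^2\,dv.
\end{equation}
Also, \eqref{eq:temp} gives $F_m^\sharp(v,R)\lesssim\sigma_m(v)$ for $R\ge1$. So by \eqref{eq:osc},
\begin{equation}\label{eq:last}
F_{m'}^*(v,R)\lesssim|F_\theta(v,R)|+\sigma_m(v)\qquad(R\ge1).
\end{equation}
To obtain (2), let $R\to\infty$ in \eqref{eq:w} and \eqref{eq:saw}, and use Fatou's lemma and \eqref{eq:last} with $R=1$.

For (1) we may assume $v_0=e$. Put $\Sigma\equiv\sigma_m\chi_{\{|v|\le3R\}}$ and $E\equiv\{|v|\le3R:\sigma_m(v)\le\lambda\}$. By the Hardy--Littlewood theorem, $|\{|v|\le R\}\setminus E_R'|\lesssim|\{\Sigma>\lambda\}|$. So \eqref{eq:saw} yields \eqref{eq:dist} for $g=g_R\chi_{\{|v|\le R\}}$, and
\[
\int_{|v|\le R}|g_R|^\rho\,dv\lesssim\int_{|v|\le3R}\sigma_m^\rho\,dv.
\]
For $|v|\le R$, \eqref{eq:temp} and \eqref{eq:last} give $F_{m'}^*(\zeta)\lesssim F_m^*(v,1)+|g_R(v)|+\sigma_m(v)$. We average the $\rho$-th power of this inequality.
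\end{proof}

\subsection{Slices}\label{s43}

We return to $N$ and fix $i$. Let $\cB_i\equiv\{W\in\cB:i\in\ind(W)\}$. Let $U_i$ and $N_i$ be the subgroups whose Lie algebras are spanned by $\cB_i$ and $\cB\setminus\cB_i$. Then $U_i$ is normal and $N=U_iN_i$.

The group $U_i$ is stratified by the degree $\alpha_i$. Indeed, the subalgebra generated by $\bigoplus_{\alpha_i=1}\fn_\alpha$ is normalized by the Lie algebra of $N_i$. Their sum is thus a subalgebra containing all generators, so it equals $\fn$. We identify $U_i\rtimes(0,\infty)$ with
\[
S_i\equiv\{(v,t)\in S:v\in U_i,\ t_j=1\text{ for }j\ne i\}.
\]

Let $(h_j)_{j\ge1}$ be the Hermite basis on $N_i$ in exponential coordinates, ordered by degree. Write $(\eta\otimes h)(v\ell)\equiv\eta(v)h(\ell)$ for $v\in U_i$ and $\ell\in N_i$. The \emph{slices} $F_j\in\cS'(U_i)$ of $F\in\cS'(N)$ are given by $\la F_j,\eta\ra\equiv\la F,\eta\otimes h_j\ra$.

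\begin{lemma}\label{lem:slice}
Let $i\notin\ind(D)$, $z\in S$ and $0<\tau\le\infty$. Let $F_j$ be the slices of $D(f^z)$. Then, for $\zeta\in S_i$,
\[
[D,f]_m(z\zeta)\asymp\big\|j^{-m}(F_j)_m^*(\zeta)\big\|_{\ell^\tau},\qquad
\sum_{W\in\cB_i}[WD,f]_m(z\zeta)\asymp\big\|j^{-m}(F_j)_m^\sharp(\zeta)\big\|_{\ell^\tau}.
\]
\end{lemma}

\begin{proof}
Since $(\deg D)_i=0$, we have $D(f^{z\zeta})=(Df^z)^\zeta$. Moreover $\zeta\cdot(v\ell)=(\zeta\cdot v)\ell$. So the slices of $D(f^{z\zeta})$ are $F_j^\zeta$, and we may assume $\zeta=e$. Each $\eta\in\cS(N)$ has an expansion $\sum\eta_j\otimes h_j$. For each $m$ there is $m'$ such that
\[
\sup_jj^m\|\eta_j\|_m\lesssim\|\eta\|_{m'},\qquad\|\phi\otimes h_j\|_m\lesssim j^{m'}\|\phi\|_{m'}.
\]
This proves the first relation. In the coordinates $v\ell$, a field $W\in\cB_i$ acts as $\Ad(\ell)W$ in the variable $v$. Hence the fields $\cB_i$ on $N$ and the same fields acting in $v$ are combinations of each other, with coefficients polynomial in $\ell$. The second relation therefore follows from the first.
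\end{proof}

For fixed $t$, the substitution $x=\ell\,\delta_tv$ gives $dx=c(t)\,d\ell\,dv$. Thus an inequality between integrals over $v\in U_i$, valid at $z=(\ell,t)$ for all $\ell\in N_i$, gives the same inequality between integrals over $N$. We call this \emph{integration over the cosets}.

\section{Proof of Theorem \ref{thm:area}}\label{s5}

By \eqref{eq:temp}, $a_m(z)\lesssim|z\cdot B|^{-1/p}\|\cM_mf\|_{L^p}$. So the elements of $H^p(N)$ vanish at infinity. In view of Proposition \ref{prop:grand}, it remains to prove that $\|b_m\|_{p,2}\preceq\|a_m\|_{p,\infty}$ for all $f$ (Section \ref{s51}), and the converse for $f$ vanishing at infinity (Section \ref{s52}).

For $I\subset\{1,\ldots,r\}$, let $T_I$ be the set of $t\in T$ with $t_i\ge1$ for $i\in I$ and $t_i=1$ otherwise. On $T_I$ the symbol $dt/t$ means $\prod_{i\in I}dt_i/t_i$. By dilation and monotone convergence, it suffices to estimate integrals and suprema over $T_{\{1,\ldots,r\}}$ instead of $T$.

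\subsection{Proof of $\|b_m\|_{p,2}\preceq\|a_m\|_{p,\infty}$}\label{s51}

For $f,g\in\cS'(N)$ put
\[
\cQ_m(I;D,D')\equiv\int_{T_I}\int_N[D,f]_m^2\,[D',g]_m^2\,dx\frac{dt}t.
\]
The following key estimate moves all derivatives from $f$ to $g$.

\begin{lemma}\label{lem:words}
Suppose that $f$ or $g$ has compact support, and let $I\subset\ind(D)\cup\ind(D')$. Then
\[
\cQ_m(I;D,D')\preceq\sum\cQ_m(I';1,D''),
\]
where $(I',D'')$ runs over a finite set, independent of $f$ and $g$, of pairs with $I'\subset\ind(D'')$.
\end{lemma}

\begin{proof}
Since the $\fn_{e_i}$ generate $\fn$, the monomial $D$ is a linear combination of words of the same degree in the basis vectors of $\fn_{e_1},\ldots,\fn_{e_r}$. So we may assume that $D$ is such a word, and we use induction on its length. The case of the empty word is trivial. Let $D=XD_1$ with $X\in\fn_{e_i}$.

If $I\subset\ind(D_1)\cup\ind(D')$, we simply use $\cQ_m(I;D,D')\preceq\cQ_m(I;D_1,D')$.

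Otherwise $i\in I$, and $i$ belongs neither to $\ind(D_1)$ nor to $\ind(D')$. Let $z=(\ell,t)$ with $\ell\in N_i$ and $t\in T_{I\setminus\{i\}}$. Let $F_j$ and $H_l$ be the slices of $D_1(f^z)$ and $D'(g^z)$. Apply Lemma \ref{lem:mer} to each pair $(F_j,H_l)$, multiply by a large negative power of $jl$, and add. Then use Lemma \ref{lem:slice} with $\tau=2$ on both sides, and integrate over the cosets and over $t$. The result is
\[
\cQ_m(I;XD_1,D')\preceq\cQ_m(I\setminus\{i\};D_1,D')+\sum_{W\in\cB_i}\cQ_m(I;D_1,WD').
\]
The induction hypothesis applies to every term on the right.
\end{proof}

\begin{lemma}\label{lem:carl}
For every $m$ there is $m'$ with the following property. If $\lambda>0$ and a measurable function $g\ge0$ vanishes outside $E\equiv\{\cM_mf\le\lambda\}$, then
\[
\int_T\int_Nb_{m'}(x,t)^2\Big(\int_Bg(x\delta_ty)\,dy\Big)^2dx\frac{dt}t\lesssim\lambda^2\|g\|_{L^2}^2.
\]
\end{lemma}

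\begin{proof}
We may assume that $g$ is bounded, compactly supported and not zero. First apply Lemma \ref{lem:words} to the pair $(g,1)$ in place of $(f,g)$, with $D'=1$. Only terms with $D''=1$, and hence $I'=\emptyset$, survive. Since $[1,g]_{Q+1}(x,1)\le\int|g(xy)|\la y\ra^{-Q-1}dy$, we obtain, for large $m_1$,
\begin{equation}\label{eq:L2}
\int_{T_I}\int_N[D,g]_{m_1}^2\,dx\frac{dt}t\lesssim\|g\|_{L^2}^2\qquad(I\subset\ind(D)).
\end{equation}

Let $z\in S$ and $R\equiv\inf\{|y|:z\cdot y\in E\}$. By \eqref{eq:temp}, $a_m(z)\lesssim(1+R)^C\lambda$. On the other hand, $g^z$ vanishes on $\{|y|<R\}$. If $R\ge1$, we may thus multiply test functions for $D(g^z)$ by a cut-off which vanishes on $\{|y|\le R/4\}$ and equals $1$ on $\{|y|\ge R/2\}$. This gives
\[
[D,g]_{m_2}(z)\lesssim(1+R)^{m_1-m_2}[D,g]_{m_1}(z)\qquad(m_2\ge m_1).
\]
So $a_{m_2}[D,g]_{m_2}\lesssim\lambda[D,g]_{m_1}$ for large $m_2$. By \eqref{eq:L2},
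\[
\cQ_{m_2}(I';1,D'')\lesssim\lambda^2\|g\|_{L^2}^2\qquad(I'\subset\ind(D'')).
\]
Now use Lemma \ref{lem:words} for $\cQ_{m'}(\{1,\ldots,r\};D,1)$ with $D\in\cW$, and note that $\int_Bg^z\,dy\lesssim[1,g]_{m'}(z)$.
\end{proof}

Suppose that $f\ne0$ and $\cM_mf\in L^p$. Then $\cM_mf$ is positive everywhere. For $j\in\mathbb Z$, let $Z_j$ be the set of $z\in S$ for which $j$ is the least integer such that $\{\cM_mf\le2^j\}$ fills at least half of $z\cdot B$. These sets partition $S$. Put $\Lambda\equiv C(M[(\cM_mf)^{p/2}])^{2/p}$, so that $\|\Lambda\|_{L^p}\lesssim\|\cM_mf\|_{L^p}$. If $z\in Z_j$, then $\cM_mf>2^{j-1}$ on half of $z\cdot B$. For large $C$, \eqref{eq:av} therefore gives $\Lambda\ge2^j$ on $z\cdot B$. Define
\[
A_j(x)^2\equiv\int_T\int_B(\chi_{Z_j}b_{m'}^2)(x\delta_ty,t)\,dy\frac{dt}t.
\]
Then $A_j$ vanishes outside $\{\Lambda\ge2^j\}$, and $\int_Tb_{m'}^2\,dt/t\lesssim\sum_jA_j^2$ by \eqref{eq:temp}.

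Given $w\ge0$, take $g\equiv(Mw)^{1/2}\chi_{\{\cM_mf\le2^j\le\Lambda\}}$. For $z\in Z_j$ we have $\int_Bw^z\lesssim(\int_Bg^z)^2$. So Fubini's theorem and Lemma \ref{lem:carl} give
\[
\int_NA_j^2w\,dx\lesssim4^j\int_{\{\Lambda\ge2^j\}}Mw\,dx.
\]
If $p\le2$, take $w=1$. By H\"older's inequality,
\[
\|b_{m'}\|_{p,2}^p\lesssim\sum_j\|A_j\|_{L^p}^p\lesssim\sum_j2^{jp}|\{\Lambda\ge2^j\}|\lesssim\|\Lambda\|_{L^p}^p.
\]
If $p>2$, we have $\int\sum_jA_j^2w\lesssim\int\Lambda^2Mw$, and we take the supremum over the unit ball of $L^{(p/2)'}$. In both cases $\|b_{m'}\|_{p,2}\lesssim\|\cM_mf\|_{L^p}$.

\subsection{Proof of $\|a_m\|_{p,\infty}\preceq\|b_m\|_{p,2}$}\label{s52}

Let $f$ vanish at infinity. For disjoint sets $I,J\subset\{1,\ldots,r\}$ put
\[
\cN_m(I,J;D)\equiv\Big\|\Big(\int_{T_I}\sup_{s\in T_J}[D,f]_m(\cdot,ts)^2\frac{dt}t\Big)^{\frac12}\Big\|_{L^p}.
\]

\begin{lemma}\label{lem:steps}
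Let $i\notin I$, and write $I'\equiv I\cup\{i\}$ and $J'\equiv J\setminus\{i\}$.
\begin{enumerate}
\item If $i\in\ind(D)$, then $\cN_m(I,J;D)\lesssim\cN_m(I',J';D)$.
\item If $i\notin\ind(D)$ and $i\in J$, then
\[
\cN_m(I,J;D)\preceq\cN_m(I,J';D)+\sum_{W\in\cB_i}\cN_m(I',J';WD).
\]
\item If $i\notin\ind(D)$, then $\cN_m(I,\emptyset;D)\preceq\sum_{W\in\cB_i}\cN_m(I',\emptyset;WD)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:temp}, $\sup_{t_i\ge1}[D,f]_m^2\lesssim\int_1^\infty[D,f]_m^2\,dt_i/t_i$.

(2) Fix $\rho<\min(p,1)$ and $t\in T$ with $t_i=1$. Put
\[
g_t(x)\equiv[D,f]_m(x,t)+\sum_{W\in\cB_i}\Big(\int_{T_{\{i\}}}[WD,f]_m(x,ts)^2\frac{ds}s\Big)^{\frac12}.
\]
Apply Lemma \ref{lem:rev}(1) with $v_0=e$ to the slices of $D(f^{(x,t)})$, and add over $j$. Use Lemma \ref{lem:slice} with $\tau=\rho$ on the left and $\tau=\infty$ on the right. Together with \eqref{eq:av} for $U_i$, this gives
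\[
\sup_{s\in T_{\{i\}}}[D,f]_{m'}(x,ts)^\rho\lesssim M[g_t^\rho](x).
\]
Now move the supremum over the variables in $J'$ inside $M$ and inside the integral defining $g_t$. The boundedness of $M$ on $L^{p/\rho}(N;L^{2/\rho}(T_I))$ gives (2).

(3) Put
\[
g^2\equiv\int_{T_I}[D,f]_{m'}^2\frac{dt}t,\qquad
\Sigma^2\equiv\sum_{W\in\cB_i}\int_{T_{I'}}[WD,f]_m^2\frac{dt}t.
\]
The slices of $D(f^z)$ vanish at infinity, because $f$ does.

Let $p<2$. Put $E\equiv\{\Sigma\le\lambda\}$ and $E_0\equiv\{M\chi_{N\setminus E}<c\}$, so that $|N\setminus E_0|\lesssim|N\setminus E|$. For $z=(\ell,t)$ with $t\in T_I$, let $E_z\equiv\{v\in U_i:z\cdot v\in E\}$. If $c$ is small, then \eqref{eq:av} shows that $z\cdot v\in E_0$ implies $v\in(E_z)'$. Apply Lemma \ref{lem:rev}(2) to each slice and use Lemma \ref{lem:slice} with $\tau=2$. Integration over the cosets and over $t$ gives $\int_{E_0}g^2\lesssim\int_E\Sigma^2$. Thus \eqref{eq:dist} holds.

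Let $p>2$, and let $0<w_0\in L^{(p/2)'}$. Put $w\equiv\sum_{k\ge0}(2\|M\|)^{-k}M^kw_0$, where the norm is taken in $L^{(p/2)'}$. By \eqref{eq:av}, for each $t$ and almost all $\ell$ the function $v\mapsto w(\ell\,\delta_tv)$ is an $A_1$ weight on $U_i$, with a uniform constant. The weighted part of Lemma \ref{lem:rev}(2) gives $\int g^2w_0\lesssim\int\Sigma^2w$ in the same way as above, and we conclude by duality. For $p=2$ we take $w=1$.
\end{proof}

Start with $\cN_m(\emptyset,\{1,\ldots,r\};1)$. Use (1) and (2) until $J$ is empty, and then (1) and (3) until $I=\{1,\ldots,r\}$. The inclusion $I\subset\ind(D)$ is preserved. A factor is added to $D$ only when $\ind(D)$ grows, so all resulting monomials belong to $\cW$. Hence $\|a_m\|_{p,\infty}\preceq\|b_m\|_{p,2}$, and Theorem \ref{thm:area} is proved.

\section{Application to symmetric spaces: proof of Theorem \ref{thm:sym}}\label{s6}

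The kernel $P$ decays slowly, so Proposition \ref{prop:grand} does not apply to it. Let $u=f_P$, and keep the notation \eqref{eq:pairs}. By H\"older's inequality $f$ vanishes at infinity. By Theorem \ref{thm:area} and Proposition \ref{prop:grand}, it suffices to show that
\[
\|G\|_{p,q}\sim\|\overline G\|_{p,q}\sim\|c_m\|_{p,q}
\]
for large $m$. We recall the necessary facts in Section \ref{s61}, and prove the two inequalities in Sections \ref{s62} and \ref{s63}.

\subsection{The Poisson kernel}\label{s61}

For each $y$, the function $\gamma\mapsto P_\gamma(y)$ is positive and harmonic. So Harnack's inequality and interior estimates give
\begin{equation}\label{eq:harn}
P_\gamma\sim P,\qquad|E*P|\lesssim P
\end{equation}
for $\gamma$ in a compact set and for each compactly supported distribution $E\in\mathcal E'(N)$.

It is classical that $P^{-2}$ is a polynomial and that $\int P^{3/4}<\infty$; see \cite[Chapter IV]{He} and \cite{KW,St83}. By \eqref{eq:harn} and integrability, $P$ tends to zero at infinity. A polynomial which tends to infinity grows at least like a positive power of $|y|$. Hence, for some $\varepsilon>0$,
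\begin{equation}\label{eq:mom}
\int_N\la y\ra^\varepsilon P(y)\,dy<\infty.
\end{equation}

Left translations of $S$ are isometries, so $u^z$ and $\tilde Du^z$ are harmonic. Write $d\gamma=dy\,ds/s$ on $S$. By \eqref{eq:lr2} and the mean value inequality for powers of harmonic functions, for every compact $\Omega\subset S$ there is a compact $\Omega'$ such that
\begin{equation}\label{eq:mv}
\sup_{\gamma\in\Omega}G(z\gamma)^\rho\lesssim\int_{\Omega'}G(z\gamma)^\rho\,d\gamma\qquad(0<\rho\le1).
\end{equation}
After enlarging $\Omega'$, we may replace $G$ on the right by $\overline G$.

Finally we quote a theorem of Oshima and Sekiguchi \cite{OS}; see also van den Ban and Schlichtkrull \cite{BS}. The Poisson transform maps the distributions on the Furstenberg boundary bijectively onto the functions of at most exponential growth which are annihilated by all invariant differential operators without constant term. By Baire's theorem and the closed graph theorem, for every $L$ there is then $k$ such that
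\begin{equation}\label{eq:OS}
|\la F,\phi\ra|\lesssim\|\phi\|_{C^k}\sup_{\gamma\in S}e^{-Ld(e,\gamma)}|F_P(\gamma)|
\end{equation}
for all distributions $F$ and smooth functions $\phi$ on the boundary. Here $F_P$ is the Poisson transform and $d$ is the Riemannian distance.

\subsection{The lower estimate}\label{s62}

Here $0<p<\infty$ is arbitrary. The function $f^z$ is integrable on the boundary, and the Poisson transform commutes with the action of $N$. Apply \eqref{eq:OS} to $F=f^z$ or $F=\tilde Df^z$, and to $\phi=\eta/P$ with $\eta\in C_c^\infty(N)$. The Lie algebra of $\mathbf G$ acts on $N$ by polynomial vector fields, so $\|\phi\|_{C^k}\lesssim\|\eta\|_m$ for large $m$. Also $\la\gamma\ra\lesssim e^{Cd(e,\gamma)}$. By \eqref{eq:lr} and \eqref{eq:lr2}, for every $L$ and large $m$,
\[
c_m(z)\lesssim\sup_{\gamma\in S}\la\gamma\ra^{-L}G(z\gamma).
\]
We insert \eqref{eq:mv} at the point $z\gamma$. The Jacobian of $\gamma'\mapsto\gamma\gamma'$ and its inverse are $O(\la\gamma\ra^C)$, and $\la\gamma\gamma'\ra\lesssim\la\gamma\ra^2$ for $\gamma'\in\Omega'$. So, for every $L$ and large $m$,
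\[
c_m(z)^\rho\lesssim\int_S\la\gamma\ra^{-L}G(z\gamma)^\rho\,d\gamma,
\]
and likewise with $\overline G$. Now \eqref{eq:vv} gives $\|c_m\|_{p,q}\lesssim\min(\|G\|_{p,q},\|\overline G\|_{p,q})$.

\subsection{The upper estimate}\label{s63}

\begin{lemma}\label{lem:dom}
There are a measure $\mu$ on $S$ and $\varepsilon>0$, independent of $f$ and $m$, such that
\[
\int\la\gamma\ra^\varepsilon d\mu(\gamma)<\infty,\qquad G(z)\lesssim\int c_m(z\gamma)\,d\mu(\gamma).
\]
\end{lemma}

\begin{proof}
A \emph{bump of type $D$ at $\gamma$} is a function $(D^{\mathsf T}\eta)_\gamma$, where $D^{\mathsf T}$ is the transpose and $\eta$ lies in a fixed bounded subset of $C_c^\infty(N)$. This subset will be enlarged finitely many times. The pairing of such a bump with $f^z$ is $O([D,f]_m(z\gamma))$.

\emph{Step 1.} Let $\Phi=E*P$ with $E\in\mathcal E'(N)$. We decompose $\Phi$ into bumps of type $1$. Let $(\chi_j)_{j\ge0}$ be a smooth dyadic partition of unity with $\la y\ra\sim2^j$ on the support of $\chi_j$. Let $0\le\phi\in C_c^\infty(B)$ with $\int\phi=1$, and put $s_j\equiv2^{-Cj}$. Then
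\[
\Phi=\sum_{j\ge0}\int_N\chi_j\Phi\,\phi_{(y,s_j)}\,dy,
\]
and only $y$ with $\la y\ra\sim2^j$ contribute. If $C$ is large, the polynomial maps $v\mapsto y(\delta_{s_j}v)y^{-1}$ have bounded coefficients for these $y$. By \eqref{eq:harn}, all derivatives of $v\mapsto\Phi(y\delta_{s_j}v)$ are then $O(P(y))$ on $B$. So the integrand is $P(y)$ times a bump at $(y,s_j)$. By \eqref{eq:mom}, $\Phi$ is an integral of bumps of type $1$ against a measure which integrates a positive power of $\la\gamma\ra$. The decomposition converges absolutely when paired with $f^z$ or its translates. Taking $\Phi=P$, we obtain the lemma for $G=|u|$.

\emph{Step 2.} Write $\lambda_v$ for the unit mass at $v$, so that $\lambda_v*\psi_\gamma=\psi_{v\gamma}$. Let $v$ range over a compact subset of $U_i$, and let $\psi=(D^{\mathsf T}\eta)_\gamma$ be a bump. We claim that $(\lambda_e-\lambda_v)*\psi$ is a sum of $O(\log(2\la\gamma\ra))$ bumps at points $\gamma'$ with $\la\gamma'\ra\lesssim\la\gamma\ra^C$. Their type is $D$ if $i\in\ind(D)$, and $WD$ with $W\in\cB_i$ otherwise.

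The first case is trivial. In the second, let $d_l\in S_i$ be the dilation with $t_i=2^l$, and put $v'\equiv\gamma^{-1}v\gamma\in U_i$. For a suitable $k\sim\log(2\la\gamma\ra)$, the element $v''\equiv d_k^{-1}v'd_k$ lies in the unit ball of $U_i$. We have
\[
\eta-\eta_{v'}=\sum_{l=0}^{k-1}(\eta-\eta_{d_1})_{d_l}+(\eta-\eta_{v''})_{d_k}-\sum_{l=0}^{k-1}(\eta-\eta_{d_1})_{v'd_l}.
\]
Both $\eta-\eta_{d_1}$ and $\eta-\eta_{v''}$ have integral zero over every coset of $U_i$. By \eqref{eq:div} on $U_i$ and the proof of Lemma \ref{lem:slice}, they have the form $\sum_{W\in\cB_i}W\eta_W$ with $\eta_W$ bounded in $C_c^\infty(N)$. Since $i\notin\ind(D)$, the operator $D^{\mathsf T}$ commutes with the action of $S_i$. Also $D^{\mathsf T}W=-(WD)^{\mathsf T}$. As $(\lambda_e-\lambda_v)*\psi=(D^{\mathsf T}(\eta-\eta_{v'}))_\gamma$, the claim follows.

\emph{Step 3.} Identify $D$ with the distribution $\eta\mapsto D\eta(e)$. Products then become convolutions, and $t^{\deg D}Du(z)=\la f^z,D*P\ra$. Put
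\[
\mathcal K_i\equiv\sum_{W\in\cB_i}W*\mathcal E'(N).
\]
This is a two-sided ideal of $\mathcal E'(N)$. Indeed, if $\Ad(y)W=\sum_{W'\in\cB_i}p_{W'}(y)W'$, then $E*W=\sum W'*(p_{W'}E)$. Moreover,
\[
W=-(\lambda_e-\lambda_{\exp W})+\Big(\int_0^1(\lambda_e-\lambda_{\exp\xi W})\,d\xi\Big)*W.
\]
Hence each element of $\mathcal K_i$ is a finite sum of terms $\nu*E$, where $E\in\mathcal E'(N)$ and $\nu$ is an average of $\lambda_e-\lambda_v$ over a compact set of $v\in U_i$.

Let $D\in\cW$. It is a combination of words in the generators, in each of which every index occurs. Such a word lies in $\mathcal K_{i_1}*\cdots*\mathcal K_{i_r}$ for a permutation $(i_1,\ldots,i_r)$. We decompose the factors from left to right, each time absorbing $E$ into the next ideal. Thus $D*P$ is a finite sum of terms
\[
\nu_1*\cdots*\nu_r*E*P,
\]
where $\nu_j$ is an average as above on $U_{i_j}$. Apply Step 1 to $E*P$, and then Step 2 once for each $\nu_j$. The resulting bumps have types in $\cW$. The measure describing their positions still integrates a positive power of $\la\gamma\ra$. This proves the lemma for $G=|\nabla_*u|$.
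\end{proof}

Let $\|\cdot\|_{p,q}^{\rm d}$ be defined as $\|\cdot\|_{p,q}$, with $T$ replaced by $\{2^k:k\in\mathbb Z\}^r$ and the counting measure. The use of a logarithmic bound for shifts follows Stein \cite{St83}.

\begin{lemma}\label{lem:shift}
Let $0<\rho<\min(p,1)$. Then, for $\gamma\in S$,
\[
\|z\mapsto c_m(z\gamma)\|_{p,q}^{\rm d}\lesssim\log^{n/\rho}(2\la\gamma\ra)\,\|c_m\|_{p,q}.
\]
\end{lemma}

\begin{proof}
Let $\gamma=(y,s)$, and let $\xi$ be the coordinates \eqref{eq:coord} of $y$. Put $\epsilon\equiv c\la\gamma\ra^{-C}$. For suitable $c$ and $C$, all points $y'$ with coordinates in $\xi+[0,\epsilon]^n$ lie in $\gamma\cdot B$. Let $\mathcal A_tg(x)$ be the average of $g(x\delta_ty')$ over these points. By \eqref{eq:temp},
\[
c_m((x,t)\gamma)^\rho\lesssim\mathcal A_t[c_m(\cdot,ts)^\rho](x).
\]
For dyadic $t$, the operator $\mathcal A_t$ is a composition of $n$ one-dimensional averages along the fields $W_k$, over intervals $2^l[\xi_k,\xi_k+\epsilon]$ with $l\in\mathbb Z$. The supremum over $l$ of such averages has norm $O(\log(2+|\xi_k|/\epsilon))$ on $L^\sigma$ for $1<\sigma<\infty$; see \cite[Chapter II, \S\S4 and 5.10]{St93}. The adjoint averages have the same form.

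Hence $(g_t)\mapsto(\mathcal A_tg_t)$ has norm $O(\log^n(2\la\gamma\ra))$ on $L^\sigma(\ell^\infty)$. The same bound holds on $L^\sigma(\ell^1)$ by duality, and on $L^\sigma(\ell^{q/\rho})$ by interpolation. Take $\sigma=p/\rho$, and use \eqref{eq:temp} to return from dyadic $t$ to $T$.
\end{proof}

We conclude the proof of Theorem \ref{thm:sym}. For a suitable compact $\Omega$,
\[
\|G\|_{p,q}+\|\overline G\|_{p,q}\lesssim\big\|z\mapsto\sup_{\gamma\in\Omega}G(z\gamma)\big\|_{p,q}^{\rm d}.
\]
By \eqref{eq:mv} with $\rho=1$ and Lemma \ref{lem:dom}, this supremum is dominated by $\int c_m(z\gamma)\,d\mu'(\gamma)$. Here $\mu'\equiv(\chi_{\Omega'}d\gamma)*\mu$, which also integrates $\la\gamma\ra^\varepsilon$.

Let $\gamma_j$ run over the points $(\delta_sy,s)$, where $s$ is dyadic and $y$ belongs to a maximal $1$-separated subset of $N$. The sets $\gamma_j(B\times[1,2]^r)$ cover $S$ with bounded overlap. Let $\mu_j$ be their $\mu'$-measures. Then, for some $C_0$,
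\[
\sum_j\mu_j\la\gamma_j\ra^{\varepsilon/2}<\infty,\qquad\sum_j\la\gamma_j\ra^{-C_0}<\infty.
\]
By \eqref{eq:temp}, $\int c_m(z\gamma)\,d\mu'(\gamma)\lesssim\sum_j\mu_jc_m(z\gamma_j)$. With $\bar p\equiv\min(p,1)$, Lemma \ref{lem:shift} gives
\[
\|G\|_{p,q}+\|\overline G\|_{p,q}\lesssim\Big(\sum_j\big(\mu_j\la\gamma_j\ra^{\varepsilon/4}\big)^{\bar p}\Big)^{1/\bar p}\|c_m\|_{p,q}.
\]
The series converges for $p\ge1$. By H\"older's inequality it also converges for $p<1$ if $\varepsilon p/(4(1-p))>C_0$. So we may take $p_0=4C_0/(4C_0+\varepsilon)<1$. The proof is complete.

\section{Examples}\label{s7}

We describe the simplest irreducible case, show that the hypothesis on generators is needed, and check that $H^p(N)$ is not trivial.

\begin{example}
For $SL(3,\mathbb R)/SO(3)$, the group $N$ is the Heisenberg group with $[X,Y]=Z$. The dilations multiply $X$, $Y$ and $Z$ by $t_1$, $t_2$ and $t_1t_2$, and
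\[
\cW=\{Z,\ XY,\ YX,\ XZ,\ ZX,\ YZ,\ ZY,\ Z^2\}.
\]
\end{example}

\begin{example}
The abelian group $\mathbb R^3$ with the same dilations is not $2$-stratified, and Theorem \ref{thm:area} fails on it already for $p=2$. By Plancherel's theorem, the term $D=\partial_3$ contributes to $\|V(u)\|_{L^2}^2$ the multiplier
\[
\int_T|t_1t_2\xi_3\,\widehat\varphi(-t_1\xi_1,-t_2\xi_2,-t_1t_2\xi_3)|^2\frac{dt}t.
\]
By Fatou's lemma it tends to infinity as $\xi\to(0,0,1)$. On the Heisenberg group this term is controlled through the relation $Z=XY-YX$ in the proof of Lemma \ref{lem:words}.
\end{example}

\begin{example}
Let $kp>Q$, and choose $0\ne X_i\in\fn_{e_i}$. The enveloping algebra $\mathcal U$ of $\fn$ is a Noetherian domain, so there is a non-zero $D\in\bigcap_iX_i^k\mathcal U$. Let $f=D\psi$ and $u=f_\varphi$ with $\psi,\varphi\in C_c^\infty(N)$. Integration by parts gives $|u(x,t)|\lesssim(1+\max_it_i)^{-k}$, and $u(x,t)=0$ unless $|x|\lesssim1+\max_it_i$. Hence $u^+(x)\lesssim\la x\ra^{-k}$, and $f\in H^p(N)$.
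\end{example}

\begin{thebibliography}{99}

\bibitem{BS} E. P. van den Ban and H. Schlichtkrull, Asymptotic expansions and boundary values of eigenfunctions on Riemannian symmetric spaces, J. Reine Angew. Math. 380 (1987).

\bibitem{BGS} D. L. Burkholder, R. F. Gundy and M. L. Silverstein, A maximal function characterization of the class $H^p$, Trans. Amer. Math. Soc. 157 (1971).

\bibitem{Chen} J. Chen, Fefferman--Stein type distribution function inequalities on product spaces, arXiv:2611.11186.

\bibitem{CCLLO} P. Chen, M. G. Cowling, M.-Y. Lee, J. Li and A. Ottazzi, Flag Hardy space theory on Heisenberg groups and applications, arXiv preprint (2021).

\bibitem{CFLY} M. G. Cowling, Z. Fan, J. Li and L. Yan, Characterizations of product Hardy spaces on stratified groups by singular integrals and maximal functions, arXiv preprint (2022).

\bibitem{FS71} C. Fefferman and E. M. Stein, Some maximal inequalities, Amer. J. Math. 93 (1971).

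\bibitem{FS72} C. Fefferman and E. M. Stein, $H^p$ spaces of several variables, Acta Math. 129 (1972).

\bibitem{FoSt} G. B. Folland and E. M. Stein, Hardy Spaces on Homogeneous Groups, Princeton University Press, 1982.

\bibitem{GS} R. F. Gundy and E. M. Stein, $H^p$ theory for the poly-disc, Proc. Nat. Acad. Sci. U.S.A. 76 (1979).

\bibitem{He} S. Helgason, Groups and Geometric Analysis, Academic Press, 1984.

\bibitem{INNS} M. Izuki, T. Nogayama, T. Noi and Y. Sawano, Weighted local Hardy spaces with variable exponents, arXiv preprint (2022).

\bibitem{KW} A. W. Knapp and R. E. Williamson, Poisson integrals and semisimple groups, J. Analyse Math. 24 (1971).

\bibitem{Ko} A. Kor\'anyi, A survey of harmonic functions on symmetric spaces, Proc. Sympos. Pure Math. 35, Part 1, Amer. Math. Soc., 1979.

\bibitem{KP1} A. Kor\'anyi and R. B. Putz, Local Fatou theorem and area theorem for symmetric spaces of rank one, Trans. Amer. Math. Soc. 224 (1976).

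\bibitem{KP2} A. Kor\'anyi and R. B. Putz, An area theorem for products of symmetric spaces of rank one, Bull. Sci. Math. 105 (1981).

\bibitem{MM} M.-P. Malliavin and P. Malliavin, Int\'egrales de Lusin--Calder\'on pour les fonctions biharmoniques, Bull. Sci. Math. 101 (1977).

\bibitem{Me} K. G. Merryfield, On the area integral, Carleson measures and $H^p$ in the polydisc, Indiana Univ. Math. J. 34 (1985).

\bibitem{OS} T. Oshima and J. Sekiguchi, Eigenspaces of invariant differential operators on an affine symmetric space, Invent. Math. 57 (1980).

\bibitem{Rey} G. Rey, Merryfield's inequality for multiparameter martingales, arXiv:2506.02974.

\bibitem{RS} F. Ricci and E. M. Stein, Multiparameter singular integrals and maximal functions, Ann. Inst. Fourier 42 (1992).

\bibitem{Ry} V. S. Rychkov, Littlewood--Paley theory and function spaces with $A_p^{\rm loc}$ weights, Math. Nachr. 224 (2001).

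\bibitem{Sj} P. Sj\"ogren, Admissible convergence of Poisson integrals in symmetric spaces, Ann. of Math. 124 (1986).

\bibitem{ST} T. Steger and B. Trojan, Littlewood--Paley theory for triangle buildings, J. Geom. Anal. 28 (2018).

\bibitem{St70} E. M. Stein, Some problems in harmonic analysis suggested by symmetric spaces and semi-simple groups, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 1.

\bibitem{St83} E. M. Stein, Boundary behavior of harmonic functions on symmetric spaces: maximal estimates for Poisson integrals, Invent. Math. 74 (1983).

\bibitem{St93} E. M. Stein, Harmonic Analysis, Princeton University Press, 1993.

\bibitem{SS} E. M. Stein and B. Street, Multi-parameter singular Radon transforms II: the $L^p$ theory, Adv. Math. 248 (2013).

\bibitem{StTo} J.-O. Str\"omberg and A. Torchinsky, Weighted Hardy Spaces, Lecture Notes in Math. 1381, Springer, 1989.

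\end{thebibliography}

\end{document}
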